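\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Sone}{\mathbb S}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\e}{\mathrm e}
\newcommand{\av}{\operatorname{av}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[Ordering under a weak crystal field]{A note on the ordering of the planar XY model under a weak crystal field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that below a temperature of order $p^{-2}$ an arbitrarily weak $p$-fold crystal field produces long-range order and a positive domain wall tension in the XY model on $\Z^2$, as predicted by Jos\'e, Kadanoff, Kirkpatrick and Nelson. Both quantities are bounded above and below by powers of the field, with exponents which agree to leading order at low temperature.
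\end{abstract}
\maketitle

The subject of this note is the XY model on $\Z^2$ in a crystal field. The spins are angles $\theta_x\in\Sone=\R/2\pi\Z$, and the formal Gibbs weight is $\e^{-\mathcal H}$ with
\begin{equation}\label{ham}
-\mathcal H(\theta)=\beta\sum_{x\sim y}\cos(\theta_x-\theta_y)+h\sum_x\cos p\theta_x .
\end{equation}
The first sum runs over nearest neighbour edges, and:
\begin{itemize}
\item $p\ge2$ is an integer, so that the rotations by multiples of $2\pi/p$ are symmetries;
\item $\beta>0$ and $h>0$. Our interest is in $h\downarrow0$ at fixed $\beta$.
\end{itemize}

\begin{rem}
The sign of $h$ is immaterial, since a rotation by $\pi/p$ reverses it. The positive constants $c,C$ may change from line to line and may depend on the accuracy parameters $\epsilon,\delta$ below. They never depend on $p$, $\beta$, $h$ or the volume.
\end{rem}

Let $\langle\cdot\rangle^0_r$ be the Gibbs state in $[-r,r]^2$ with $\theta\equiv0$ outside. The spontaneous magnetization is the decreasing limit
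$$
m=\lim_{r\to\infty}\langle\cos\theta_0\rangle^0_r .
$$
If $m>0$, there are at least $p$ distinct Gibbs states. Next, let $\ZZ_N^k$ be the partition function on the torus $(\Z/N\Z)^2$, with $\theta_x-\theta_y$ replaced by $\theta_x-\theta_y+2\pi k/p$ on the seam formed by the edges from $y=(N-1,t)$ to $x=(0,t)$. For $k=1,\dots,p-1$ this twist forces a domain wall. Its lower and upper tensions $\tau_k^-\le\tau_k^+$ are the lower and upper limits of $-N^{-1}\log(\ZZ_N^k/\ZZ_N^0)$.

At $h=0$ both $m$ and $\tau_k^\pm$ vanish. At low temperature the correlations then decay like a power \cite{MS}, \cite{FS}; see \cite{O}, and \cite{PW} for the Villain model, for recent and much finer descriptions of this phase. In 1977 Jos\'e, Kadanoff, Kirkpatrick and Nelson \cite{JKKN} predicted that the crystal field destroys it, however small $h$ is, as soon as the spin wave stiffness $\beta_{\rm eff}\approx\beta$ exceeds $p^2/8\pi$. In particular, the ordering temperature should stay away from zero as $h\downarrow0$. Their scaling theory gives
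\begin{equation}\label{pred}
m\approx h^{\Delta_1/(2-\Delta_p)},\qquad \tau\approx h^{1/(2-\Delta_p)},\qquad \Delta_q=\frac{q^2}{4\pi\beta_{\rm eff}} .
\end{equation}
For a fixed anisotropy, order at sufficiently low temperature is classical, and follows from contour estimates or from comparison with the Ising model \cite{M}, \cite{KPV}, \cite{FL}, \cite{BF}. The range of temperatures obtained in this way shrinks to zero with the anisotropy. The obstacle is that a domain wall costs at most $C\sqrt{\beta h}$ per unit length, while on shorter scales the system looks like the massless XY model, vortices included. The case $p=2$ is special in having a monotone cluster representation \cite{Ch}. For $p\ge3$ we know of no earlier proof that an interval of temperatures survives the limit $h\downarrow0$. We prove this for every $p$, with a threshold of the predicted order $p^2$ and with the leading terms of the exponents in \eqref{pred}.

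\begin{thm}\label{main}
For every $\epsilon\in(0,1)$ there is $C_\epsilon<\infty$ such that, for all $p\ge2$, $\beta\ge C_\epsilon p^2$ and $h\in(0,1]$,
\begin{equation}\label{mbound}
c\,h^{(1+\epsilon)/(8\pi\beta)}\le m\le C\,h^{1/(8\pi\beta)}
\end{equation}
and
\begin{equation}\label{tbound}
c\,h^{1/2+\epsilon}\le\tau_k^-\le\tau_k^+\le C\sqrt{\beta h},\qquad k=1,\dots,p-1 .
\end{equation}
\end{thm}

Since $m$ and $\tau_k^-$ are non-decreasing in $h$, they are positive for every $h>0$ in this range of $\beta$.

\begin{rem}
Our constant $C_\epsilon$ is far from the predicted $1/8\pi$. Thus we do not show that for $p\le4$ the order persists up to the Kosterlitz--Thouless temperature. Nor do we claim exponential decay of truncated correlations in the ordered states.
\end{rem}

\vskip 0.1in
We shall compare \eqref{ham} with models carrying random phases. Let $V,I$ be finite sets, let $\chi=(\chi_\alpha)_{\alpha\in I}$ be integer linear forms on $\Sone^V$, and let $J_\alpha\ge0$. For $\omega\in\Sone^I$ put
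$$
\ZZ(\omega)=\int\exp\Big\{\sum_\alpha J_\alpha\cos\big(\chi_\alpha(\theta)+\omega_\alpha\big)\Big\}\,d\theta ,
$$
with $d\theta$ the normalized Haar measure, and write $\langle\cdot\rangle_\omega$ for the corresponding expectation. By Ginibre's inequalities \cite{G}, for $q\in\Z^V$ the correlation $\langle\cos q\cdot\theta\rangle_0$ is non-negative and non-decreasing in every $J_\alpha$. We also need
\begin{align}
|\langle\e^{iq\cdot\theta}\rangle_\omega|&\le\langle\cos q\cdot\theta\rangle_0,\label{mmp}\\
2\,\ZZ(\omega)\ZZ(a)&\le\ZZ(0)\big(\ZZ(\omega+a)+\ZZ(\omega-a)\big).\label{twist}
\end{align}
The first inequality is due to Messager, Miracle-Sol\'e and Pfister \cite{MMP}. The second is an analogue of an inequality for lattice Gaussians in \cite{RS}. Both follow from Ginibre's substitution $(\theta,\theta')=(u+v,u-v)$, which gives, for $s,t\in\R^I$,
$$
\ZZ(s+t)\ZZ(s-t)=\iint\exp\Big\{2\sum_\alpha J_\alpha\cos(\chi_\alpha(u)+s_\alpha)\cos(\chi_\alpha(v)+t_\alpha)\Big\}\,du\,dv .
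$$
Expanding the exponential shows that this is a positive semi-definite kernel in $(s,t)$. The choice $s=(\omega+a)/2$, $t=(\omega-a)/2$ yields \eqref{twist}. For \eqref{mmp}, take $s=t=\omega/2$ and insert, for an arbitrary real $\gamma$, the factor
$$
\cos q\cdot\theta'-\cos(q\cdot\theta+2\gamma)=2\sin(q\cdot u+\gamma)\sin(q\cdot v+\gamma).
$$
Differentiating and using \eqref{mmp}, we see that $\ZZ(a)/\ZZ(0)$ is non-increasing in every $J_\alpha$.

Now let $H$ be a closed subgroup of $\Sone^I$ containing $\chi(\Sone^V)$. Sample $\omega$ from the law
\begin{equation}\label{law}
\P(d\omega)=K^{-1}\exp\Big\{\sum_\alpha J_\alpha\cos\omega_\alpha\Big\}\,d\omega ,
\end{equation}
where $d\omega$ is the Haar measure of $H$. The maps $\omega\mapsto\omega+\chi(\theta)$ are called gauge transformations.

\begin{prop}\label{compare}
{\rm(i)} If $|F|\le1$ and $F(\omega+\chi(\theta))=\e^{iq\cdot\theta}F(\omega)$ for all $\omega\in H$ and all $\theta$, then
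$$
\langle\cos q\cdot\theta\rangle_0\ge|\E F| .
$$
{\rm(ii)} If $G\subset H$ is gauge invariant and $a\in H$, then
$$
\frac{\ZZ(a)}{\ZZ(0)}\,\P(G)\le\frac{\P(G+a)+\P(G-a)}2 .
$$
\end{prop}

\noindent{\it Proof:}\ Substitute $\omega+\chi(\theta)$ for $\omega$ and average over $\theta$. This gives
$$
\E F=K^{-1}\int_HF(\omega)\,\ZZ(\omega)\,\langle\e^{iq\cdot\theta}\rangle_\omega\,d\omega .
$$
In particular $K=\int_H\ZZ(\omega)d\omega$, so (i) follows from \eqref{mmp}. Also $\P(G\pm a)=K^{-1}\int_G\ZZ(\omega\pm a)d\omega$, so (ii) follows by integrating \eqref{twist} over $G$. \qed

\vskip 0.1in
For $H=\Sone^I$ the law \eqref{law} is Nishimori's \cite{N}. Part (i) is then the route by which Garban and Spencer \cite{GS}, following a remark of Fr\"ohlich, deduce order in the three-dimensional XY model from the synchronization theorem of \cite{AMMSS}.

Informally, Proposition~\ref{compare} reduces the theorem to a problem of estimation. We observe the increments $\theta_x-\theta_y$ with a small noise and the angles $p\theta_x$ with an almost uniform noise, and we have to recover distant differences of $\theta$. Suppose that the edge observations let us transport angles across a square of side $L$ while losing only a small power of $L$ in amplitude. We can then add up the $L^2$ faint site signals coherently. For large $L$ this fixes the direction of the square up to a multiple of $2\pi/p$. What remains is a $\Z/p\Z$-valued problem on the lattice of squares, with rare errors, and a contour argument solves it.

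The difficulty is in the transport. The number of scales below $L$ diverges as $h\downarrow0$, so the accuracy must not deteriorate from one scale to the next. The next theorem provides this. Distances are taken in the sup-norm. A square of side $s$ is a translate $B$ of $\{0,\dots,s-1\}^2$, and $x_B$ is its lower left corner. Two squares of side $s$ are \emph{adjacent} if they lie in a common square of side $3s$. Edges are oriented upwards or to the right, and the gradient of $\theta$ is the edge function ${\rm d}\theta$.

\begin{thm}\label{key}
For each $\delta\in(0,1)$ there are an integer $b\ge100$ and $J_0<\infty$ with the following property. Let $J\ge J_0$, let the edge variables $\xi_e\in\Sone$ be independent with density proportional to $\e^{J\cos t}$, and let $s\in\{1,b,b^2,\dots\}$. Then there are translation covariant $\Sone$-valued functions of $\xi$,
$$
c_B,\qquad\Theta(x,B)\quad(x\in B),\qquad\Theta(B,B')\quad(B,B'\text{ adjacent}),
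$$
indexed by squares of side $s$, such that:
\begin{enumerate}
\item They depend only on edges with both ends within distance $4s$ of $B$.
\item Replacing $\xi$ by $\xi+{\rm d}\theta$ adds $\theta_x-\theta_{x_B}$ to $\Theta(x,B)$, and adds $\theta_{x_B}-\theta_{x_{B'}}$ to $\Theta(B,B')$.
\item The error $\mathcal E(B,B')=\Theta(B,B')+c_B-c_{B'}$ satisfies $\E|\e^{i\mathcal E(B,B')}-1|^2\le C/J$.
\item For every integer $q\ge1$ with $J\ge J_0q^2$, the average
$$
M_q(B)=s^{-2}\sum_{x\in B}\e^{iq(\Theta(x,B)-c_B)}
$$
has a real mean $\lambda_q(s)\ge s^{-(1+\delta)q^2/(4\pi J)}$, and
$$
\|M_q(B)/\lambda_q(s)-1\|_{L^2}\le Cq^2/J .
$$
\end{enumerate}
\end{thm}

No gauge covariance is claimed for $c_B$, which enters only the analysis and not the estimators. Theorem~\ref{key} is proved in the second half of the note. We first use it to obtain the main result.

\vskip 0.2in
\noindent{\it Proof of Theorem~\ref{main}:}\ The upper bounds are standard. The complex shift $\theta\to\theta+iu$ of \cite{MS} gives, for every finitely supported real $u$,
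$$
\log m\le-u_0+\beta\sum_e(\cosh{\rm d}u(e)-1)+h\sum_x(\cosh pu_x-1).
$$
Take $\rho=h^{-1/2}$ and $u_x=(2\pi\beta)^{-1}\log_+\big(\rho/(1\vee\|x\|_2)\big)$. The edge term is at most $(4\pi\beta)^{-1}\log\rho+C$. Since $p\le2\pi\beta$, the site term is at most $Ch\rho^2=C$. This proves the upper bound in \eqref{mbound}.

For \eqref{tbound}, change variables so that the twist is spread evenly over $w=\lceil\sqrt{\beta/h}\,\rceil$ columns of edges. Jensen's inequality and the symmetry $\theta\to-\theta$ give
$$
-\log(\ZZ_N^k/\ZZ_N^0)\le N\big(2\pi^2\beta/w+2hw\big)\le CN\sqrt{\beta h}.
$$

We turn to the lower bounds, and work on a torus of large side $N$. Fix $\delta=\epsilon/10$ and take $b,J_0$ from Theorem~\ref{key}. Let $\ell$ be the smallest power of $b$ with $\ell\ge h^{-1/2}$. Let $L$ be the smallest power of $b$ with $L\ge C_1\ell^{1+4\delta}$, where $C_1\ge1$ is chosen later. Thus
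\begin{equation}\label{L}
L\le Ch^{-(1+4\delta)/2}.
\end{equation}
By the $s$-grid we mean the points of the torus with both coordinates in $\{0,s,\dots,(\lfloor N/s\rfloor-1)s\}$. Its spacings lie in $[s,2s)$.

We first spend a small part of the coupling on amplifying the field. Consider the balls $D$ of radius $6\ell$ around the points of the $\ell$-grid. Each site lies in at most $169$ of them, and $|D|\le169\ell^2$. To each site $x$ assign a ball $D(x)$ whose centre is within distance $\ell$ of $x$. Let $\langle\cdot\rangle_D$ be the model \eqref{ham} in $D$ with free boundary conditions and with parameters
$$
\beta'=\delta\beta/169,\qquad h'=1/(169\ell^2).
$$

\begin{prop}\label{amplify}
If $C_\epsilon$ is large enough, then for every site $x$,
$$
\mu_x:=\langle\cos p\theta_x\rangle_{D(x)}\ge\mu:=\ell^{-2\delta}/1000 .
$$
\end{prop}

\noindent{\it Proof:}\ Apply Theorem~\ref{key} with $J=\beta'$ and $s=\ell$. For large $C_\epsilon$ we have $\lambda_p(\ell)\ge\ell^{-\delta}$. Let $B^+$ be the $4\ell$-neighbourhood of a square $B$ of side $\ell$, and consider the free model in $B^+$ with coupling $\beta'$ and no field. Proposition~\ref{compare}(i), with $H=\Sone^I$ and $F=\e^{ip(\Theta(x,B)-\Theta(y,B))}$, shows that in this model
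$$
\sum_{x,y\in B}\langle\cos p(\theta_x-\theta_y)\rangle\ge\ell^4\,\E|M_p(B)|^2\ge\ell^{4-2\delta}.
$$
So for some point of $B$ the sum over $y$ is at least $\ell^{2-2\delta}$. Translate this point to the given site $x$. Then $B^+\subset D(x)$, and by Ginibre's inequalities the bound persists in $D(x)$.

Now switch on the field $h'$. The partition function grows by a factor of at most $\e^{h'|D|}\le\e$. In the numerator of $\mu_x$ all terms of the expansion in $h'$ are non-negative, and we keep the linear one. By rotation invariance at zero field, $\mu_x\ge h'\ell^{2-2\delta}/(2\e)\ge\mu$. \qed

\vskip 0.1in
Put $J=(1-\delta)\beta$, and let the index set $I$ consist of:
\begin{itemize}
\item one term ${\rm d}\theta(e)$ with coupling $J$ for each edge $e$ of the torus;
\item for each ball $D$, all the edge and site terms of $\langle\cdot\rangle_D$; we denote this family by $\chi_D$.
\end{itemize}
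The total coupling on an edge is at most $\beta$, and the total field at a site is at most $\ell^{-2}\le h$. By monotonicity it is enough to bound correlations from below, and twist ratios from above, in this model.

Let $H$ be the product of a full circle for each term of the first kind and of the groups $\chi_D(\Sone^D)$. Under \eqref{law}, $\omega$ consists of edge variables $\xi$ as in Theorem~\ref{key} and of the images $\chi_D(\zeta^D)$ of samples $\zeta^D$ from $\langle\cdot\rangle_D$. All of these are independent.

Let $a_k$ be equal to $2\pi k/p$ on all edge terms in the seam, and to zero on all other terms. In any square of side less than $N/2$ it agrees with $\chi(\theta)$ for some $\theta$ with values in $\{0,2\pi k/p\}$. Hence $a_k\in H$.

The variables
$$
U_x=\frac{\mu}{\mu_x}\exp\big\{ip\,\zeta_x^{D(x)}\big\}
$$
are functions of $\omega$, with $|U_x|\le1$ and $\E U_x=\mu$. A gauge transformation multiplies $U_x$ by $\e^{ip\theta_x}$.

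The squares of side $L$ with corners in the $L$-grid form an $n\times n$ coarse torus, $n=\lfloor N/L\rfloor$, in which neighbouring squares are adjacent. For such a square define
$$
W_B=L^{-2}\sum_{x\in B}U_x\,\e^{-ip\Theta(x,B)} .
$$
A gauge transformation multiplies $W_B$ by $\e^{ip\theta_{x_B}}$. Given $\xi$, the mean of $\e^{ipc_B}W_B$ is $\mu\overline{M_p(B)}$. Its variance is at most $9\ell^2/L^2$, because each ball is assigned to at most $9\ell^2$ sites. Since $\lambda_p(L)\ge L^{-\delta}$ and $(1+4\delta)(1-\delta)\ge1+2\delta$,
\begin{equation}\label{Wconc}
\Big\|\frac{\e^{ipc_B}W_B}{\mu\lambda_p(L)}-1\Big\|_{L^2}\le\frac{Cp^2}J+\frac{3000\,\ell^{1+2\delta}}{L^{1-\delta}}\le\frac{C}{C_\epsilon}+\frac{3000}{\sqrt{C_1}} .
\end{equation}
Given $\xi$, $W_B$ is a non-zero trigonometric polynomial in the $\zeta^D$. So the gauge invariant event that some $W_B$ vanishes is null, and we set all estimators to zero on it.

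A \emph{section} is a choice of angles $\sigma_B$ with $\e^{ip\sigma_B}=W_B/|W_B|$. For an angle, $|\cdot|$ is its distance to $0$ in $\Sone$. The coarse edge from $B'$ to $B$ is \emph{frustrated} if
$$
|\Theta(B,B')-\sigma_B+\sigma_{B'}|\ge\pi/p .
$$
Let $\mathcal N(\omega)$ be the least number of frustrated edges, and call the sections which attain it \emph{optimal}. A gauge transformation moves sections by $\sigma_B\mapsto\sigma_B+\theta_{x_B}$ and preserves frustration. In particular $\mathcal N$ is gauge invariant.

\begin{prop}\label{contour}
If $C_1$ and $C_\epsilon$ are large enough, the following hold for all large $N$.

{\rm(i)} The event $G=\{\mathcal N(\omega)<\mathcal N(\omega+a_k)\text{ for }k=1,\dots,p-1\}$ has probability at least $1-\e^{-n}$.

{\rm(ii)} For any two squares $B,B'$ of the coarse torus, with probability at least $19/20$ every optimal section satisfies $|\sigma_B+c_B-\sigma_{B'}-c_{B'}|\le1/10$.
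\end{prop}

\noindent{\it Proof:}\ We use the minimum weight argument of \cite{DKLP}. Call a coarse edge $BB'$ \emph{good} if $|\mathcal E(B,B')|\le1/p$ and if $|\arg(\e^{ipc_B}W_B)|\le1/10$ holds at both of its ends. Otherwise call it \emph{bad}. By \eqref{Wconc} and Theorem~\ref{key}(3), the probability that an edge is bad is as small as we wish. Edges whose coarse distance exceeds an absolute constant involve disjoint sets of the independent variables $\xi_e,\zeta^D$.

Connectedness of sets of coarse edges refers to the dual torus. A connected set is \emph{heavy} if at least half of its edges are bad. There are at most $C^t$ connected sets of $t$ edges through a given edge, and each has $2^t$ subsets. Any $t/2$ edges contain $ct$ independent ones. Hence, for any prescribed $\pi_0>0$, we can arrange that
\begin{equation}\label{heavy}
\P(\text{a given edge lies in a heavy set of }t\text{ edges})\le\pi_0^t,\qquad t\ge1.
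\end{equation}
For small $\pi_0$ and large $n$, the event $A$ that there is no heavy set of $n$ or more edges has probability at least $1-\e^{-n}$.

Take the reference section $\sigma^*_B=-c_B+p^{-1}\arg(\e^{ipc_B}W_B)$. For a $\Z/p\Z$-valued function $\eta$ on coarse edges, let ${\rm cost}(\eta)$ be the number of edges $e$, from $B'$ to $B$, with
$$
|\Theta(B,B')-\sigma_B^*+\sigma_{B'}^*-2\pi\eta(e)/p|\ge\pi/p .
$$
On a good edge $|\Theta(B,B')-\sigma_B^*+\sigma_{B'}^*|\le6/(5p)$. So a good edge is counted exactly when $\eta(e)\ne0$.

The sections are the functions $\sigma^*+2\pi g/p$ with $g$ taking values in $\Z/p\Z$. Thus $\mathcal N(\omega)$ is the least cost of an exact form $\eta={\rm d}g$. Adding $a_k$ to $\omega$ leaves every $W_B$ unchanged, and adds $2\pi k/p$ to $\Theta(B,B')$ on one column of horizontal coarse edges. Therefore $\mathcal N(\omega+a_k)$ is the cost of some form which is closed but not exact.

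Let $\eta$ be closed. Its restriction to any component $\Gamma$ of its support is closed too. If $|\Gamma|<n$, then some row and some column of the coarse torus contain no edge of $\Gamma$, so this restriction is exact. Moreover, setting $\eta$ to zero on a component which is not heavy strictly lowers the cost.

Assume that $A$ occurs. A closed non-exact form has components with at least $n$ edges. Deleting all of them leaves an exact form of smaller cost. Hence $A\subset G$, which proves (i).

In the same way, on $A$ an optimal form ${\rm d}g$ has only components with fewer than $n$ edges, and all of them are heavy. Write its restriction to such a component as ${\rm d}g_\Gamma$. The function $g_\Gamma$ is constant on the union of the rows and columns which contain no edge of $\Gamma$. This union contains every vertex at distance more than $|\Gamma|+1$ from $\Gamma$. So $g_B=g_{B'}$, unless some heavy set $\Gamma$ is within distance $|\Gamma|+1$ of $B$ or $B'$. By \eqref{heavy}, the probability of that is at most $C\sum_tt^2\pi_0^t$. A single bad edge is heavy, so outside this event we also have $|\sigma^*_B+c_B|\le1/(10p)$, and likewise for $B'$. This proves (ii). \qed

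\vskip 0.1in
By its definition, $G$ is disjoint from $G+a_k$ and from $G-a_k$. Proposition~\ref{compare}(ii) therefore gives $\ZZ_N^k/\ZZ_N^0\le2\e^{-n}$. Hence $\tau_k^-\ge1/L$, and \eqref{L} yields the lower bound in \eqref{tbound}.

For $x\in B$ and $y\in B'$, let $F_{xy}$ be the average over all optimal sections of
$$
\exp\big\{i\big(\Theta(x,B)+\sigma_B-\Theta(y,B')-\sigma_{B'}\big)\big\}.
$$
A gauge transformation multiplies it by $\e^{i(\theta_x-\theta_y)}$. Moreover,
$$
L^{-4}\sum_{x\in B,\,y\in B'}F_{xy}=M_1(B)\overline{M_1(B')}\,\Phi ,
$$
where $|\Phi|\le1$, and $\E|\Phi-1|\le1/5$ by Proposition~\ref{contour}(ii). By Theorem~\ref{key}(4), the product $M_1(B)\overline{M_1(B')}$ is within $\lambda_1(L)^2/4$ of $\lambda_1(L)^2$ in $L^1$. Proposition~\ref{compare}(i) now shows that on the torus
$$
L^{-4}\sum_{x\in B,\,y\in B'}\langle\cos(\theta_x-\theta_y)\rangle\ge\tfrac12\lambda_1(L)^2 .
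$$
Given $r$, take $B$ and $B'$ more than $2r+2$ apart, and condition on the spins outside the balls of radius $r$ around $x$ and $y$. By \eqref{mmp}, each correlation on the left is at most $(\langle\cos\theta_0\rangle_r^0)^2$. Consequently $m\ge\lambda_1(L)/\sqrt2$. The lower bound in \eqref{mbound} follows from Theorem~\ref{key}(4) and \eqref{L}, since $(1+\delta)(1+4\delta)/(1-\delta)\le1+\epsilon$. \qed

\vskip 0.2in
\noindent{\it Proof of Theorem~\ref{key}:}\ From now on we regard $\xi_e$ as a real number in $(-\pi,\pi]$. It is symmetric, and as $J\to\infty$,
\begin{equation}\label{vm}
\E\xi_e^2=\frac{1+o(1)}J,\qquad\E\,\e^{t\xi_e}\le\e^{Ct^2/J}\quad(t\in\R).
\end{equation}
We locate faces and edges by their lower left points. For an edge function $\phi$, we write ${\rm d}\phi(P)$ for its circulation around the face $P$, and $|\phi|_2,|\phi|_\infty$ for its $\ell^2$ and $\ell^\infty$ norms. The adjoint of ${\rm d}$ for the scalar products $(\cdot,\cdot)$ is ${\rm d}^*$. A random field is \emph{$R$-local} if it is a translation covariant function of $\xi$ whose value at each point depends only on the edges located within distance $R$. It is \emph{odd} if it changes sign with $\xi$, almost surely.

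If the real circulation ${\rm d}\xi$ were gauge invariant, linear averaging would do the job. But only ${\rm d}\xi\bmod2\pi$ is invariant. Its representative $r_0\in(-\pi,\pi]$ differs from ${\rm d}\xi$ by a sparse gas of vortices. We remove these scale by scale. The grouping of charges into neutral clusters on rapidly growing scales is modelled on \cite{FS} and on renormalization decoders such as that of \cite{BH}. A related reconstruction problem for the free field is solved in \cite{GSe}. Put
$$
R_0=J,\qquad R_{j+1}=10R_j^{7/5}.
$$

\begin{prop}\label{unwrap}
If $J$ is large enough, there are real face functions $r_j$, integer face functions $\nu_j$ and integer edge functions $\kappa_j$, $j\ge0$, with $r_0$ as above, such that with $\xi_j=\xi+2\pi\sum_{i<j}\kappa_i$:
\begin{enumerate}
\item[(a)] $r_j={\rm d}\xi_j+2\pi\nu_j$, and $r_j$ is a function of ${\rm d}\xi\bmod2\pi$.
\item[(b)] $r_j$, $\nu_j$ and $\xi_j$ are odd and $R_j$-local.
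\item[(c)] $\kappa_j(e)=0$ unless $\nu_j\ne0$ somewhere within distance $R_{j+1}$ of $e$. The sum of $|\kappa_j|$ over any square of side $\lceil R_{j+1}\rceil$ is at most $CR_j^{3/2}$.
\item[(d)] $\P(\nu_j(0)\ne0)\le R_j^{-20}$.
\item[(e)] $\|(\phi,\xi_j-\xi)\|_{L^4}\le|\phi|_2/J$ for every finitely supported $\phi$.
\end{enumerate}
\end{prop}

\noindent{\it Proof:}\ All constants in this proof are absolute. Property (a) defines $\nu_0$. To pass from $j$ to $j+1$, write $R=R_j$ and $\rho=R^{7/5}$. Let $f(x)=1$ for $|x|\le R^{6/5}$, let $f(x)=0$ for $|x|\ge\rho$, and interpolate linearly in $\log|x|$. Then
\begin{equation}\label{f}
|{\rm d}^*f|_2^2\le\frac C{\log R},\qquad|{\rm d}^*f|_\infty\le\frac C{R^{6/5}\log R}.
\end{equation}
With $f_z=f(\cdot-z)$, define the test
$$
T(z)=\frac{(f_z,r_j)}{2\pi}=T_0(z)+(f_z,\nu_j),\qquad T_0(z)=\frac{({\rm d}^*f_z,\xi_j)}{2\pi}.
$$
For $z\ne z'$, each of $T(z)\pm T(z')$ is a non-zero linear form in $\xi$ plus a countably valued term. So the numbers $|T(z)|$ are almost surely distinct.

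Call $z$ a \emph{peak} if $|T(z)|>|T(z')|$ whenever $0<|z'-z|\le2\rho$. Let $Q(z)$ be the integer nearest to $T(z)$, with ties rounded towards zero, if $z$ is a peak and $|T(z)|\le R^{1/10}+1$. Otherwise let $Q(z)=0$. Set
$$
r_{j+1}=r_j-2\pi Q,\qquad\tilde\nu=\nu_j-Q .
$$
A \emph{cluster} is a non-empty subset of the support of $\tilde\nu$ with diameter at most $2\rho$ and at distance more than $2\rho$ from the rest of the support. Distinct clusters are disjoint. A cluster is \emph{removable} if the sum of $\tilde\nu$ over it is zero and the sum of $|\tilde\nu|$ is at most $2R^{1/10}$.

In each removable cluster, join every face $P$ to the lexicographically first face by a dual path, first horizontal and then vertical, which carries $\tilde\nu(P)$ units. This gives an integer edge function of $\ell^1$ norm at most $8R^{3/2}$, whose circulation is the restriction of $\tilde\nu$ to the cluster. Let $\kappa_j$ be the sum of these functions, and let $\nu_{j+1}=\tilde\nu-{\rm d}\kappa_j$. Thus $\nu_{j+1}$ is $\tilde\nu$ with the removable clusters erased.

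Properties (a) and (b) pass to $j+1$, the new range being at most $7\rho+R+1\le R_{j+1}$. A removable cluster has at least two points and at most one peak, so it meets the support of $\nu_j$. Only boundedly many clusters contribute to a square of side $\lceil R_{j+1}\rceil$. This proves (c).

Next we show that (d) for all $i<j$ implies (e) for $j$, together with
\begin{equation}\label{mgf}
\E\,\e^{(\phi,\xi_j)}\le\e^{C|\phi|_2^2/J}\qquad\text{if }|\phi|_\infty\le R_j^{-9/8}.
\end{equation}
For $i<j$, tile the plane by squares $B$ of side $\lceil R_{i+1}\rceil$, and put $V_{i,B}=2\pi(\phi1_B,\kappa_i)$. These variables are centred, because $\kappa_i$ is odd. For fixed $i$ they split into $16$ classes, each made of independent variables. By (c) and (d),
$$
|V_{i,B}|\le CR_i^{3/2}|\phi1_B|_\infty,\qquad\P(V_{i,B}\ne0)\le R_i^{-17}.
$$
Hence $\|V_{i,B}\|_{L^4}\le R_i^{-2}|\phi1_B|_2$. The sum over a class has $L^4$ norm at most $CR_i^{-2}|\phi|_2$, and summing over classes and over $i$ gives (e).

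For \eqref{mgf}, use H\"older's inequality with exponent $2$ for $(\phi,\xi)$ and exponent $2^{i+6}$ for each class of level $i$. We have $2^{i+6}|V_{i,B}|\le C2^iR_i^{3/2}R_{i+1}^{-9/8}\le1$. Also $\E\e^Y\le\e^{\E Y^2}$ for centred $Y$ with $|Y|\le1$. With \eqref{vm}, the logarithm of the left side of \eqref{mgf} is at most $|\phi|_2^2\,(C/J+\sum_i2^{i+6}R_i^{-4})$, as required.

We now prove (d) by induction, along with the auxiliary bound
\begin{equation}\label{aux}
\E\exp\big\{R_j^{-1/12}X_j\big\}\le2,\qquad X_j=\sum_{|P|\le R_j}|\nu_j(P)| .
\end{equation}
For $j=0$ we have $|\nu_0|\le2$, and $\nu_0(P)\neq0$ requires $|\xi_e|\ge\pi/4$ on some side of $P$. These edge events are independent and have probability at most $C\e^{-cJ}$. Both claims follow.

Assume them up to $j$. Let $\mathcal W$ be the ball of radius $R_{j+1}=10\rho$ around the origin, and let $S=\sum_{\mathcal W}|\nu_j|$. Put $t=R^{-1/12}$. By (d), \eqref{aux} and the Cauchy--Schwarz inequality, $\E\e^{tX_j/2}\le1+R^{-2}$. We can cover $\mathcal W$ by at most $R$ balls of radius $R$ with centres in $\lfloor R\rfloor\Z^2$. The corresponding translates of $X_j$ split into $25$ classes of independent variables. H\"older's inequality gives
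\begin{equation}\label{S}
\E\,\e^{tS/50}\le(1+R^{-2})^R\le3/2 .
\end{equation}
There are at most $121$ peaks in $\mathcal W$, so $X_{j+1}\le S+CR^{1/10}$. Since $R_{j+1}^{-1/12}\le R^{-7/60}$, \eqref{S} implies \eqref{aux} for $j+1$.

For (d), consider three events:
\begin{itemize}
\item The support of $\nu_j$ in $\mathcal W$ has diameter more than $2R$. By (b) and (d), the probability is at most $|\mathcal W|^2R^{-40}\le R^{-34}$.
\item $S>R^{1/10}$. By \eqref{S}, the probability is at most $2\exp\{-R^{1/60}/50\}$.
\item $|T_0(z)|>1/10$ for some $z\in\mathcal W$. By \eqref{f} we may apply \eqref{mgf} to $\phi=\pm500(\log R)\,{\rm d}^*f_z/2\pi$. The probability is at most $2|\mathcal W|R^{-50+C/J}\le R^{-34}$.
\end{itemize}
Their total probability is less than $R_{j+1}^{-20}=10^{-20}R^{-28}$. Suppose that none of them occurs. We claim that $\nu_{j+1}(0)=0$.

If $\nu_j$ vanishes on $\mathcal W$, then $|T(0)|\le1/10$ and the claim is clear. Otherwise pick $w\in\mathcal W$ in its support, and let $q=\sum_{\mathcal W}\nu_j$. By \eqref{f},
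\begin{equation}\label{test}
|T(z)-qf(w-z)|\le\frac1{10}+\frac{CR^{1/10}R}{R^{6/5}}\le\frac15,\qquad|z|\le9\rho .
\end{equation}
In this range, $Q(z)=0$ whenever $|z-w|>\rho$. If $|w|>\rho$, it follows that $\tilde\nu(0)=0$, and we are done.

Let $|w|\le\rho$. If $q=0$, then $Q$ vanishes on $\{|z|\le9\rho\}$. If $q\ne0$, let $z_*$ maximize $|T|$ on $\{|z-w|\le\rho\}$. Then $|T(z_*)|\ge|T(w)|\ge|q|-1/5$. By \eqref{test}, $z_*$ is a peak, it is the only peak in that ball, and $|T(z_*)-q|\le1/5$. Hence $Q(z_*)=q$.

In either case the restriction of $\tilde\nu$ to $\{|z|\le9\rho\}$ is supported within distance $\rho$ of $w$. Its sum is zero, and its $\ell^1$ norm is at most $2R^{1/10}$. Its support is therefore empty or a removable cluster, and the claim follows. \qed

\vskip 0.1in
It remains to construct the transport. Let $j(s)$ be the largest $j$ with $R_j\le s$, and let $j(s)=0$ if there is none. Write $\bar\theta_B$ for the average of a real function $\theta$ over $B$. All deterministic choices below are made covariantly under translations.

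For a square $B$ of side $s$, choose $\psi_B$ on the edges of $B$ so that $(\psi_B,{\rm d}\theta)=\bar\theta_B-\theta_{x_B}$ for all real $\theta$. Set
$$
c_B=(\psi_B,\xi_{j(s)}).
$$
For a single site, $c_B=0$.

We define $\Theta(B,B')$ for two kinds of pairs, with $B$ of side $s$ in both:
\begin{itemize}
\item $B'$ is adjacent to $B$. Then $\hat B$ is a square of side $3s$ containing both, and $j=j(s)$.
\item $B'$ has side $bs$, and $B$ is one of the $b^2$ \emph{children} into which it is tiled. Then $\hat B=B'$ and $j=j(bs)$.
\end{itemize}
Let $\mathcal G$ be the pseudo-inverse of the graph Laplacian of $\hat B$, and put
$$
\phi_{B,B'}={\rm d}\,\mathcal G\Big(\frac{1_B}{|B|}-\frac{1_{B'}}{|B'|}\Big)
$$
on the edges of $\hat B$. Then $(\phi_{B,B'},{\rm d}\theta)=\bar\theta_B-\bar\theta_{B'}$. Let $\gamma$ be the unit flow along a path from $x_{B'}$ to $x_B$ in $\hat B$. The flow $\phi_{B,B'}-\psi_B+\psi_{B'}-\gamma$ has no divergence, so it equals ${\rm d}^*w$ for a function $w$ on the faces of $\hat B$. Define
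$$
\Theta(B,B')=(\gamma,\xi)+(w,r_j)\pmod{2\pi}.
$$
For $x\in B$, let $\{x\}=B_0\subset B_1\subset\dots\subset B_k=B$ be the chain of successive children, and put $\Theta(x,B)=\sum_{i<k}\Theta(B_i,B_{i+1})$.

Property (2) holds because $\gamma$ is integer valued and $r_j$ is gauge invariant. Property (1) follows from (b), together with the fact that $r_0(P)$ depends only on the sides of $P$. More precisely, $M_q(B)$ depends only on the edges located within distance $s$ of $B$.

Define $\mathcal E(B,B')=\Theta(B,B')+c_B-c_{B'}$ for both kinds of pairs, and let $i=j(s)$. The side of $\hat B$ is less than $bR_{i+1}$, which is at most $\min(R_i^2,R_{i+2})$ if $J$ is large given $b$. In particular $j\in\{i,i+1\}$. By (c) and (d), outside an event of probability at most $CR_i^{-16}\le J^{-8}$ we have $\nu_j=0$ and $\xi_j=\xi_i$ on all of $\hat B$. In that case $(w,r_j)=({\rm d}^*w,\xi_j)$, and so
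\begin{equation}\label{linear}
\mathcal E(B,B')=(\phi_{B,B'},\xi_j)\pmod{2\pi}.
\end{equation}
By \eqref{vm} and (e), uniformly in $j$ and $\phi$,
\begin{equation}\label{mom}
\E(\phi,\xi_j)^2\le(1+o(1))\frac{|\phi|_2^2}J,\qquad\|(\phi,\xi_j)\|_{L^4}\le\frac{C|\phi|_2}{\sqrt J}.
\end{equation}

The Laplacian of a square of side $t$ has eigenvalues $4\sin^2(\pi k_1/2t)+4\sin^2(\pi k_2/2t)$, where $0\le k_1,k_2<t$. For $k\neq0$, the corresponding eigenvalue of $t^{-2}\mathcal G$ is at most $(\pi\|k\|_2)^{-2}+Ct^{-2}$. For adjacent squares this gives $|\phi_{B,B'}|_2\le C$, and (3) follows from \eqref{linear} and \eqref{mom}.

Finally we prove (4). Fix $B'$ of side $t=bs$, and let $\av$ denote the average over its children $B$. The vectors $1_B/s$ are orthonormal, so $\av|\phi_{B,B'}|_2^2$ is at most the sum of the $b^2$ largest eigenvalues of $t^{-2}\mathcal G$. Therefore, with an absolute constant $C$,
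\begin{equation}\label{energy}
\av\phi_{B,B'}=0,\qquad\av|\phi_{B,B'}|_2^2\le\frac{\log b}{2\pi}+C .
\end{equation}
Fix $b\ge100$ so large that the last expression is at most $(1+\delta/4)\log b/2\pi$. From here on constants depend on $b$, and $u=q^2/J\le1/J_0$ is as small as we need.

Put $Y_B=\e^{iq\mathcal E(B,B')}-1$ and $Y^*=\max_B|Y_B|\le2$. When \eqref{linear} holds, the linear terms in $\av Y_B$ cancel, so that $|\av Y_B|\le\frac12q^2\av(\phi_{B,B'},\xi_j)^2$. By \eqref{mom} and \eqref{energy},
\begin{equation}\label{Y}
\|Y^*\|_{L^2}\le C\sqrt u,\qquad\|\av Y_B\|_{L^2}\le C_2u,\qquad\E|\av Y_B|\le\Big(1+\frac\delta2\Big)\frac{u\log b}{4\pi}.
\end{equation}

The means $\lambda=\lambda_q(s)$ and $\lambda'=\lambda_q(bs)$ are real, since all our angles are odd. Let $v$ and $v'$ be the standard deviations of $M_q(B)$ and $M_q(B')$. We prove by induction that $v\le2C_2u\lambda$, along with the bound on $\lambda$ in (4). For $s=1$ both hold, since $M_q=1$. By construction $M_q(B')=\av\big[M_q(B)(1+Y_B)\big]$, that is,
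$$
M_q(B')=\av M_q(B)+\lambda\av Y_B+\mathcal R,\qquad\mathcal R=\av\big[(M_q(B)-\lambda)Y_B\big].
$$
Each $M_q(B)$ is independent of all but at most $25$ of these variables. So the standard deviations of $\av M_q(B)$ and of $\av|M_q(B)-\lambda|$ are at most $5v/b\le v/20$. The latter average has $L^2$ norm at most $v$, and $|\mathcal R|\le Y^*\av|M_q(B)-\lambda|$. Whatever the dependence between the two factors, it follows that
$$
\E|\mathcal R|\le C\sqrt u\,v,\qquad\|\mathcal R\|_{L^2}\le v\|Y^*\|_{L^2}+2\cdot\frac v{20}\le\frac v5 .
$$
For the second bound we split the average into its mean and its fluctuation. Using \eqref{Y} and the induction hypothesis, we obtain
$$
\lambda'\ge\lambda\Big(1-\Big(1+\frac\delta2\Big)\frac{u\log b}{4\pi}-Cu^{3/2}\Big)\ge\lambda\,b^{-(1+\delta)u/4\pi}\ge\frac34\lambda
$$
and
$$
v'\le\|M_q(B')-\lambda\|_{L^2}\le\frac v4+C_2u\lambda\le\frac32C_2u\lambda\le2C_2u\lambda' .
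$$
This closes the induction and proves (4). \qed

\end{document}
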